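# Line bundles without weak Zariski decompositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article we construct a pseudo-effective line bundle on a smooth complex projective fourfold which is not numerically the sum of a nef and an effective $\mathbb R$-divisor on any birational model. We deduce that a prime divisor can have a Zariski decomposition in the sense of Fujita and none in the sense of Nakayama.

## Introduction

On a smooth projective surface, every pseudo-effective divisor has a greatest nef subdivisor. This is the Zariski decomposition [14]. It has several generalizations to higher dimension, which are closely tied to the minimal model program. We answer two questions about them.

### 0.1. Zariski decompositions in higher dimension

Let $D$ be a pseudo-effective $\mathbb R$-divisor on a smooth projective variety $X$, and let $f:Y\to X$ be a birational model. Three notions are in use.

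* **Weak** [1]: $f^*D\equiv P+N$, where $P$ is nef and $N$ is effective.
* **Fujita** [8]: $f^*D=P+N$, where $P$ is nef, $N$ is effective, and $Q\le g^*P$ for every model $g:Y'\to Y$ and every nef $Q\le g^*f^*D$.
* **Nakayama** [12]: the positive part $P_\sigma(f^*D)=f^*D-\sum_\Gamma\sigma_\Gamma(f^*D)\Gamma$ is nef. Here $\sigma_\Gamma$ is the asymptotic multiplicity along the prime divisor $\Gamma$.

We say that $D$ *has* a decomposition of one of these types if it exists on some model. A Nakayama decomposition is a Fujita decomposition, and a Fujita decomposition is a weak one. The following facts are known.

1. The positive part of an integral divisor can be irrational (Cutkosky [6]).
2. For big divisors the notions of Fujita and Nakayama agree, and such a decomposition need not exist (Nakayama [12]).
3. Assuming the minimal model program in lower dimension, a log canonical pair has a log minimal model if and only if its log canonical divisor has a weak decomposition (Birkar [1]).
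4. There is a pseudo-effective $\mathbb R$-divisor on a threefold with no weak decomposition (Lesieutre [10]).

The last result answered a question of Nakayama and Birkar for real coefficients. Its divisor is an irrational eigenvector of a Cremona action, and the obstruction is a Zariski dense set of negative curves. To our knowledge, the following questions have remained open. The second goes back to [12, Remark III.1.17].

**Question A.** Does every pseudo-effective *line bundle* have a weak Zariski decomposition?

**Question B.** Is every Fujita decomposition a Nakayama decomposition?

### 0.2. Main results

Both answers are negative. Recall that the diminished base locus $\mathbf B_-(L)$ is the union of the stable base loci of $L+A$, where $A$ runs over the ample $\mathbb Q$-divisors.

**Theorem 0.2.1** (A line bundle with no weak decomposition). *There are a smooth projective fourfold $X$ and a line bundle $L$ on $X$ with the following properties:*

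1. *$L$ is pseudo-effective, and $\mathbf B_-(L)$ lies in a proper closed subset of $X$.*
2. *$L$ has no weak Zariski decomposition.*
3. *If $f:Y\to X$ is a model, $P$ is a nef $\mathbb R$-divisor on $Y$, and $f^*L-P$ is pseudo-effective, then $P\equiv0$.*

**Theorem 0.2.2** (Fujita does not imply Nakayama). *There are a smooth projective fivefold $W$ and a smooth prime divisor $D$ on $W$ with the following properties:*

1. *For every model $g:V\to W$, the only nef $\mathbb R$-divisor $Q\le g^*D$ is $Q=0$. In particular, $D=0+D$ is a Fujita decomposition.*
2. *$P_\sigma(g^*D)$ is not nef for any model $g:V\to W$.*

Part (1) of Theorem 0.2.1 shows that the obstruction differs from that of [10]. The decomposition in Theorem 0.2.2 is integral, so it also satisfies Fujita's original definition, which uses rational coefficients. We do not settle Question A in dimension three or Question B in dimensions three and four.

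The fourfold $X$ compactifies a family of abelian surfaces over a surface with contractible boundary, and $L$ extends a theta bundle. On each torsion multisection, the Zariski decomposition of $L$ has no positive part. Its negative part has unbounded denominators as the order of the torsion grows. A weak decomposition of $L$ would bound these denominators.

The closest work on the example is by Burgos Gil, Kramer and Kühn [5] and by Botero, Burgos Gil, Holmes and de Jong [4]. They found that the canonical extension of the theta bundle is a b-divisor which is not Cartier. We have to exclude all nef extensions. The denominators that we use reflect the known relation between local Néron heights and the pairing on component groups [3].

### 0.3. Conventions and terminology

**0.3.1.** Varieties are irreducible and defined over $\mathbb C$. A *model* of a projective variety is a birational morphism onto it from a smooth projective variety. Allowing normal models would change nothing, by resolution of singularities.

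**0.3.2.** We write $\equiv$ for numerical equivalence, and $\sim_{\mathbb Q}$, $\sim_{\mathbb R}$ for $\mathbb Q$-linear and $\mathbb R$-linear equivalence. Line bundles are often written additively.

**0.3.3.** Let $S^*$ be a projective surface with a fixed very ample divisor. On a variety $Y$ with a given morphism to $S^*$, the pullback of this divisor is denoted by $\lambda$. An $\mathbb R$-divisor on $Y$ is *contracted* if each of its components maps to a point of $S^*$.

## 1. Preliminaries

This section contains the numerical lemmas and the local computation that we need.

### 1.1. Nef divisors and contracted divisors

Let $T$ be a smooth projective surface with a surjective morphism to $S^*$. Then $\lambda^2>0$, and we have two classical facts.

* **(S1)** If $P$ is nef on $T$ and $P\cdot\lambda=0$, then $P\equiv0$. This follows from the Hodge index theorem.
* **(S2)** The contracted curves on $T$ have a negative definite intersection matrix. This follows from [11], applied to the Stein factorization.

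**Lemma 1.1.1.** *Let $Y$ be a smooth projective variety with a surjective morphism to $S^*$. Suppose that $P+N\equiv F$, where $P$ is nef, $N$ is effective and $F$ is contracted. Then $P\equiv0$ and $N$ is contracted.*

*Proof.* Let $n=\dim Y$ and let $H$ be very ample. A prime divisor $E$ satisfies $E\cdot\lambda\cdot H^{n-2}\ge0$, with equality exactly when $E$ is contracted. Intersecting the given relation with $\lambda\cdot H^{n-2}$, we find that $N$ is contracted and that $P\cdot\lambda\cdot H^{n-2}=0$.

The intersection of $n-2$ general members of $|H|$ is a smooth surface mapping onto $S^*$. By (S1), $P$ is numerically trivial on it, so $P\cdot H^{n-1}=0$. Every curve is a component of a complete intersection of multiples of $H$. Since $P$ is nef, it follows that $P\equiv0$. ∎

**Lemma 1.1.2.** *Let $g:V\to W$ be a model of a smooth projective variety, and let $Q$ be nef on $V$.*

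1. *$g^*g_*Q=Q+E$ with $E$ effective and $g$-exceptional.*
2. *For every smooth prime divisor $G\subset W$, the class $(g_*Q)|_G$ has a weak Zariski decomposition.*

*Proof.* Part (1) is the negativity lemma [9, Lemma 3.39]. The strict transform of $G$ is not a component of $E$. Pulling (1) back to a resolution of this strict transform gives (2). ∎

### 1.2. Theta bundles

Let $\pi:\mathcal A\to S$ be a principally polarized abelian scheme over a smooth variety, with zero section $0$. Let $\Theta$ be the pullback of the Poincaré bundle by the graph of the polarization. It is symmetric, relatively ample and trivialized along $0$. On each fiber it represents twice the polarization. We use the following standard facts [2], [7].

* **(A1)** For each $n$ there is a unique isomorphism $[n]^*\Theta\simeq\Theta^{\otimes n^2}$ respecting the trivializations.
* **(A2)** There is a unique hermitian metric on $\Theta$ which has translation invariant curvature on the fibers and gives norm one to the trivialization. The isomorphisms in (A1) are isometries.
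* **(A3)** If $\mathcal M$ is a line bundle with $0^*\mathcal M$ trivial, then $\mathcal M|_{\mathcal A[n]}$ is torsion.

For (A3), put $\mathcal M^\pm=\mathcal M\pm[-1]^*\mathcal M$. The theorem of the cube gives $[n]^*\mathcal M^+=n^2\mathcal M^+$ and $[n]^*\mathcal M^-=n\mathcal M^-$, and both sides are trivial on $\mathcal A[n]$.

By (A1) and (A2), the bundle $\Theta^{\otimes n^2}|_{\mathcal A[n]}$ has a canonical algebraic section $s_n$ of constant norm one.

Now consider a family of principally polarized abelian surfaces over a punctured disc with coordinate $t$. By the monodromy and nilpotent orbit theorems [13], after replacing $t$ by a root and shrinking the disc, the fibers are $\mathbb C^2/(\mathbb Z^2+\tau(t)\mathbb Z^2)$ with
$$
\tau(t)=\frac{\log t}{2\pi i}\,M+\tau_0(t).\tag{1}
$$
Here $M$ is a positive semidefinite symmetric integer matrix, and $\tau_0$ is holomorphic at $0$. If $M=0$, then $\operatorname{Im}\tau(0)>0$ by the minimum principle, so the moduli point has a limit inside the moduli space.

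Let $\ell$ be a prime and let $a,b\in\mathbb Z^2$. Put $t=u^\ell$ and
$$
x(u)=\frac{\tau(u^\ell)\,a+b}{\ell}.\tag{2}
$$
One turn of $u$ around the origin adds $Ma\in\mathbb Z^2$ to this vector. Hence $x$ is a single-valued $\ell$-torsion section over the punctured $u$-disc.

**Lemma 1.2.1.** *Let $e_0$ be a nowhere vanishing holomorphic section of $x^*\Theta$ on the punctured $u$-disc. Then the winding number of $x^*s_\ell/e_0^{\otimes\ell^2}$ around the origin is congruent to $-\ell\,{}^taMa$ modulo $\ell^2$.*

*Proof.* Local sections of $\Theta$ are functions $\varphi(t,z)$ which are $\mathbb Z^2$-periodic in $z$ and satisfy
$$
\varphi(t,z+\tau n)=\exp\!\left(-2\pi i\,{}^tn\tau n-4\pi i\,{}^tnz\right)\varphi(t,z)\qquad(n\in\mathbb Z^2).
$$
This rule does not depend on the branch of $\tau$. The norm from (A2) is
$$
|\varphi|\exp\!\left(-2\pi\,{}^ty(\operatorname{Im}\tau)^{-1}y\right),\qquad y=\operatorname{Im}z.
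$$
Since (2) is single-valued in $\mathbb C^2/\mathbb Z^2$, the value $1$ at that point defines a nowhere vanishing section $e$ of $x^*\Theta$. We have $y=(\operatorname{Im}\tau)a/\ell$, so (1) gives
$$
\|e\|=\exp\!\left(-\frac{2\pi}{\ell^2}\,{}^ta(\operatorname{Im}\tau)a\right)\asymp|u|^{{}^taMa/\ell}.
$$
As $\|s_\ell\|=1$, the function $x^*s_\ell/e^{\otimes\ell^2}$ is meromorphic at the origin, of order $-\ell\,{}^taMa$. Replacing $e$ by $e_0$ multiplies it by $(e/e_0)^{\ell^2}$, whose winding number is divisible by $\ell^2$. ∎

## 2. A family of abelian surfaces with contractible boundary

In this section we define $X$ and $L$, and study the restrictions of $L$ to torsion multisections.

### 2.1. The fourfold

Let $\mathcal S$ be a connected component of the moduli space of principally polarized abelian surfaces with level $3$ structure. It is a smooth threefold and carries a universal family. Its Satake compactification $\mathcal S^*$ is projective, and $\mathcal S^*\setminus\mathcal S$ has dimension one [7, Chapter V]. The points corresponding to surfaces of Picard number at least two lie on countably many proper subvarieties.

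Embed $\mathcal S^*$ in a projective space. Let $S^*$ be a very general hyperplane section, and put $S=S^*\cap\mathcal S$. By Bertini's theorem and the facts above:

* $S^*$ is an irreducible projective surface and $S$ is smooth;
* $S^*\setminus S$ is finite and non-empty;
* the induced family $\pi:\mathcal A\to S$ has a fiber of Picard number one, so its geometric generic fiber has Picard number one.

We use the hyperplane class of $S^*$ in Convention 0.3.3.

Choose a resolution $\bar S\to S^*$ which is an isomorphism over $S$ and for which $\Delta=\bar S\setminus S$ is a divisor. Then $\Delta$ is contracted. Choose a smooth projective compactification $X$ of $\mathcal A$ such that $\pi$ extends to a morphism $\bar\pi:X\to\bar S$. Since $\pi$ is proper,
$$
X\setminus\mathcal A=\bar\pi^{-1}(\Delta).
$$
The fibers of $\pi$ have dimension two. Hence the contracted prime divisors of $X$ are exactly the components of $X\setminus\mathcal A$.

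### 2.2. The line bundle

The next proof is a form of Tate's construction of the canonical height.

**Proposition 2.2.1.** *The bundle $\Theta$ extends to a pseudo-effective line bundle $L$ on $X$ with $\mathbf B_-(L)\cap\mathcal A=\emptyset$.*

*Proof.* Let $L_0$ be any extension of $\Theta$. Choose a model $q_0:X_1\to X$, an isomorphism over $\mathcal A$, such that $[2]$ extends to a morphism $q_1:X_1\to X$. Note that $\bar\pi q_0=\bar\pi q_1$. By (A1),
$$
q_1^*L_0\sim4q_0^*L_0+E
$$
with $E$ supported over $\Delta$. Choose an integer $c$ with $E\le3c\,q_0^*\bar\pi^*\Delta$, and put $L=L_0+c\,\bar\pi^*\Delta$. Then $4q_0^*L-q_1^*L$ is linearly equivalent to an effective divisor supported over $\Delta$. Thus, for every line bundle $B$ on $\bar S$ and every $k\ge1$, pullback by $[2]$ defines a map
$$
H^0(X,kL+\bar\pi^*B)\longrightarrow H^0(X,4kL+\bar\pi^*B).\tag{3}
$$

Since $\Theta$ is relatively ample, there are $m\ge1$ and $B$ such that $(mL+\bar\pi^*B)|_{\mathcal A}$ is generated by finitely many sections. After adding a multiple of $\Delta$ to $B$, these sections extend to $X$. By (3), the bundle $4^jmL+\bar\pi^*B$ has no base point in $\mathcal A$ for any $j\ge0$.

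Dividing by $4^jm$ and letting $j\to\infty$ shows that $L$ is pseudo-effective. If $A$ is an ample $\mathbb Q$-divisor, then $A-\bar\pi^*B/(4^jm)$ is ample for large $j$. So the stable base locus of $L+A$ does not meet $\mathcal A$. ∎

We fix this $L$. A general hyperplane section $C$ of $S^*$ is a smooth projective curve contained in $S$. Let $\gamma\subset X$ be its image under the zero section.

**Lemma 2.2.2.** *We have $L\cdot\gamma=0$, and $D\cdot\gamma\ge0$ for every pseudo-effective $\mathbb R$-divisor $D$ on $X$.*

*Proof.* The first assertion holds because $0^*\Theta$ is trivial.

Let $\mathcal M$ be a line bundle on $X$. The number $\mathcal M\cdot\gamma$ is the intersection with $\lambda$ of any extension of $0^*\mathcal M$ to $\bar S$, so it does not depend on $C$. If $\Gamma$ is a component of $\mathcal A[n]|_C$, then (A3), applied to $\mathcal M-\pi^*0^*\mathcal M$, gives
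$$
\mathcal M\cdot\Gamma=\deg(\Gamma/C)\,(\mathcal M\cdot\gamma).
$$
Thus each $\Gamma$ is numerically a positive multiple of $\gamma$. As $C$ and $n$ vary, these curves are Zariski dense in $X$. Hence $\gamma$ has non-negative intersection with every effective divisor, and the lemma follows by passing to limits. ∎

### 2.3. Denominators on torsion surfaces

**Proposition 2.3.1.** *Let $f:Y\to X$ be a model and let $Z\subsetneq Y$ be closed. For every sufficiently large prime $\ell$, there are a smooth projective surface $T$ and a morphism $j:T\to Y$ with the following properties:*

1. *$j(T)\not\subset Z$, and the induced morphism $T\to S^*$ is surjective.*
2. *$j^*f^*L\sim_{\mathbb Q}\Xi$ for a contracted $\mathbb Q$-divisor $\Xi$.*
3. *Some coefficient of $\Xi$ has denominator divisible by $\ell$.*

*Proof.* Choose a closed subset $Z'\subsetneq X$ which contains $f(Z)$ and outside which $f$ is an isomorphism. The set
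$$
\Sigma=\{s\in S:\mathcal A_s\subset Z'\}
$$
is a proper closed subset of $S$. Take an irreducible curve in $S^*$ through a point of $S^*\setminus S$ and a point of $S\setminus\Sigma$.

A branch of this curve at the first point gives a family over a punctured disc. We parametrize it so that (1) holds. The limit point lies on the Satake boundary, so $M\ne0$. Fix $t_0$ whose fiber $A_0$ is not contained in $Z'$, and fix a value of $\tau(t_0)$.

**Claim 2.3.1.1.** *For large $\ell$ there are $a,b\in\mathbb Z^2$ such that $\ell\nmid{}^taMa$ and the point $(\tau(t_0)a+b)/\ell$ of $A_0$ is not in $Z'$.*

*Proof.* The $\ell$-torsion points equidistribute in the real torus $A_0$, and $A_0\cap Z'$ is a closed set of measure zero. So the proportion of them lying in $Z'$ tends to zero. For large $\ell$ the quadratic form ${}^taMa$ is non-zero modulo $\ell$. It then vanishes on a proportion at most $2/\ell$ of $(\mathbb Z/\ell)^2$. The two conditions therefore hold simultaneously for most pairs $(a,b)$. ∎

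Define $x(u)$ by (2) with these $a,b$, and let $T_0$ be the connected component of $\mathcal A[\ell]$ containing its image. Then $T_0$ is finite étale over $S$ and is not contained in $Z'$. Let $T$ be a resolution of the strict transform in $Y$ of the closure of $T_0$, and let $j:T\to Y$ be the natural map. Property (1) holds.

The section $s_\ell$ defines a rational section of $(j^*f^*L)^{\otimes\ell^2}$ with neither zeros nor poles over $S$. Hence
$$
\Xi=\ell^{-2}\operatorname{div}(s_\ell)
$$
satisfies property (2).

The birational map $T_0\dashrightarrow T$ is defined outside a finite set, and $x$ parametrizes a branch of an algebraic curve in $T_0$. So $x$ lifts to $T$, and the lift extends holomorphically over $u=0$. Let $e_0$ be a frame, on a small full disc, of the pullback of $j^*f^*L$. By Lemma 1.2.1, the multiplicity at $u=0$ of the pullback of $\Xi$ is congruent to
$$
-\frac{{}^taMa}{\ell}\pmod{\mathbb Z}.
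$$
This multiplicity is an integer combination of the coefficients of $\Xi$, and $\ell\nmid{}^taMa$. Property (3) follows. ∎

## 3. Non-existence of weak Zariski decompositions

We now describe all weak decompositions of divisors that are not positive on $\gamma$. Theorem 0.2.1 is a consequence, and the general statement is needed again in Section 4.

### 3.1. Divisors which are not positive on $\gamma$

**Theorem 3.1.1.** *Let $D$ be an $\mathbb R$-divisor on $X$ with $D\cdot\gamma\le0$. Suppose that $f^*D\equiv P+N$ on a model $f:Y\to X$, with $P$ nef and $N$ effective. Then $P\equiv0$ and $N$ is contracted. In particular, $D$ is numerically equivalent to a divisor supported on $X\setminus\mathcal A$.*

*Proof.* We first symmetrize $D$.

**Claim 3.1.1.1.** *There are $c\in\mathbb R$ and an $\mathbb R$-divisor $B$ on $\bar S$ such that*
$$
D+[-1]^*D\sim_{\mathbb R}c\,\Theta+\pi^*B\quad\text{on }\mathcal A,
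$$
*$B\cdot\lambda\le0$, and $B$ is orthogonal to every component of $\Delta$.*

*Proof.* Let $\mathcal M$ be a line bundle on $\mathcal A$. The geometric generic fiber has Picard number one, and a symmetric algebraically trivial bundle on it is $2$-torsion. Hence a positive multiple of $\mathcal M+[-1]^*\mathcal M$ agrees with a multiple of $\Theta$ on the generic fiber. The difference comes from $S$, since $\pi$ is smooth with irreducible fibers. By linearity we obtain $c$ and $B$ satisfying the displayed relation.

Restriction to $\gamma$ gives $B\cdot\lambda=2D\cdot\gamma\le0$. By (S2), we can add a real combination of the components of $\Delta$ to $B$ so that it becomes orthogonal to all of them. This does not affect the other two properties. ∎

Choose a smooth projective variety $Y'$ with birational morphisms $\mu_\pm:Y'\to Y$ such that $f\mu_-=[-1]\circ f\mu_+$ as rational maps. Put
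$$
f'=f\mu_+,\qquad P'=\mu_+^*P+\mu_-^*P,\qquad N'=\mu_+^*N+\mu_-^*N.
$$
The claim gives
$$
P'+N'\equiv c\,f'^*L+f'^*\bar\pi^*B+F,\tag{4}
$$
where $F$ is an $\mathbb R$-divisor supported over $\Delta$.

**Claim 3.1.1.2.** *We have $c=0$ and $B\equiv0$.*

*Proof.* Let $G\subset\mathbb R$ be the additive group generated by the coefficients of $N'$ and $F$. It is finitely generated.

Apply Proposition 2.3.1 to $f'$ and $Z=\operatorname{Supp}N'\cup\operatorname{Supp}F$. For each large prime $\ell$ we obtain $j:T\to Y'$ and $\Xi$. Write $\rho=\bar\pi f'j:T\to\bar S$. Pulling back (4) gives
$$
j^*P'+j^*N'\equiv c\,\Xi+\rho^*B+j^*F.
$$
The right side has intersection $(\deg\rho)(B\cdot\lambda)\le0$ with $\lambda$. On the left, $j^*P'$ is nef and $j^*N'$ is effective. Therefore $j^*N'$ is contracted, and $j^*P'\equiv0$ by (S1).

It follows that
$$
R=j^*N'-j^*F-c\,\Xi
$$
is contracted and that $R\equiv\rho^*B$. A contracted curve on $T$ maps to a point of $\bar S$ or onto a component of $\Delta$, so it is orthogonal to $\rho^*B$. Hence $R^2=0$, and (S2) gives $R=0$ as a divisor. In particular $B\equiv0$, and
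$$
c\,\Xi=j^*N'-j^*F.
$$

Since $Y'$ is smooth, the components of $N'$ and $F$ are Cartier. So every coefficient of the right side lies in $G$. If $c\ne0$, then every coefficient of $\Xi$ lies in $\mathbb Q\cap c^{-1}G$. This is a finitely generated subgroup of $\mathbb Q$ which does not depend on $\ell$, so its elements have bounded denominators. For large $\ell$ this contradicts Proposition 2.3.1(3). ∎

Now (4) reads $P'+N'\equiv F$. By Lemma 1.1.1, $P'\equiv0$ and $N'$ is contracted. Both summands of $P'$ are nef and both summands of $N'$ are effective, so $P\equiv0$ and $N$ is contracted. Finally, $D\equiv f_*N$, and this divisor is supported on $X\setminus\mathcal A$. ∎

### 3.2. Proof of Theorem 0.2.1

Part (1) is Proposition 2.2.1.

For (2), recall that $L\cdot\gamma=0$. If $L$ had a weak decomposition, Theorem 3.1.1 would make it numerically trivial on the fibers of $\pi$. But $L$ is ample on those fibers.

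For (3), put $D=f_*P$. Then $L-D$ is pseudo-effective, so $D\cdot\gamma\le0$ by Lemma 2.2.2. By Lemma 1.1.2(1), $f^*D=P+E$ with $E$ effective. Theorem 3.1.1 gives $P\equiv0$. ∎

**Remark 3.2.1.** The pullback of $L$ to $X\times\mathbb P^k$ has no weak decomposition either, because one would restrict to a weak decomposition on a general slice $X\times\{\mathrm{pt}\}$. Question A therefore has a negative answer in every dimension at least four.

## 4. Fujita decompositions and Nakayama decompositions

In this section we obtain Theorem 0.2.2 from a projective line bundle over $X$.

### 4.1. Nef classes on the fivefold

Let
$$
p:W=\mathbb P(\mathcal O_X\oplus L)\longrightarrow X
$$
be the bundle of one-dimensional quotients. Let $D$ and $D_0$ be the sections given by the quotients $L$ and $\mathcal O_X$ respectively. They are disjoint, and we identify each with $X$. We have
$$
D\in|\mathcal O_W(1)|,\qquad D\sim D_0+p^*L,\qquad D|_D\sim L.\tag{5}
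$$
Every numerical class on $W$ is uniquely of the form $dD+p^*K$, with $d\in\mathbb R$ and $K\in N^1(X)_{\mathbb R}$.

**Lemma 4.1.1.** *If $dD+p^*K$ is pseudo-effective, then $K\cdot\gamma\ge0$.*

*Proof.* By linearity and continuity, it suffices to treat an effective integral divisor. In that case $d\ge0$ and
$$
H^0(W,dD+p^*K)=\bigoplus_{i=0}^dH^0(X,iL+K).
$$
So $iL+K$ is effective for some $i$, and Lemma 2.2.2 applies. ∎

**Proposition 4.1.2.** *Let $g:V\to W$ be a model. If $Q$ is nef on $V$ and $g^*D-Q$ is pseudo-effective, then $Q\equiv0$.*

*Proof.* Write $g_*Q\equiv dD+p^*K$. Since $D-g_*Q$ is pseudo-effective, Lemma 4.1.1 gives $K\cdot\gamma\le0$.

By Lemma 1.1.2(2) and (5), both
$$
(g_*Q)|_{D_0}\equiv K\qquad\text{and}\qquad(g_*Q)|_D\equiv dL+K
$$
have weak Zariski decompositions. Both have non-positive intersection with $\gamma$. By Theorem 3.1.1, both are numerically equivalent to divisors supported on $X\setminus\mathcal A$. Restricting to a fiber of $\pi$ gives $d=0$.

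Lemma 1.1.2(1) now gives $Q+E\equiv g^*p^*K$ with $E$ effective. The right side is numerically equivalent to a contracted divisor, so $Q\equiv0$ by Lemma 1.1.1. ∎

### 4.2. Proof of Theorem 0.2.2

(1) Let $Q\le g^*D$ be nef. By Proposition 4.1.2, $Q\equiv0$. Hence $D-g_*Q$ is an effective $\mathbb R$-divisor numerically equivalent to $D$. Write it as $cD+N$, where $N$ is effective and does not contain $D$. Then
$$
N\equiv(1-c)D.
$$
Intersection with a general fiber of $p$ shows that $c\le1$.

If $c<1$, then (5) gives $L\equiv(1-c)^{-1}N|_D$. This is a weak decomposition of $L$, contrary to Theorem 0.2.1(2). So $c=1$, and the effective divisor $N\equiv0$ is zero. Thus $g_*Q=0$. Since $Q$ and $-Q$ are both nef, Lemma 1.1.2(1) gives $Q=0$.

(2) Suppose that $P_\sigma(g^*D)$ is nef. Since $P_\sigma(g^*D)\le g^*D$, part (1) shows that it is zero. If $D'$ is the strict transform of $D$, this gives
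$$
\sigma_{D'}(g^*D)=1.
$$

Let $A$ be ample on $X$, and choose an ample divisor $H$ on $V$ such that $H-g^*p^*A$ is ample. For each rational $\varepsilon>0$, the class $L+\varepsilon A$ is big, so it is $\mathbb Q$-linearly equivalent to an effective $\mathbb Q$-divisor $G_\varepsilon$. By (5),
$$
g^*D+\varepsilon H\sim_{\mathbb Q}g^*(D_0+p^*G_\varepsilon)+\varepsilon(H-g^*p^*A).
$$
The first term is effective and does not contain $D'$. The second is ample, so it has an effective representative not containing $D'$. Letting $\varepsilon\to0$ gives $\sigma_{D'}(g^*D)=0$, a contradiction. ∎
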